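\documentclass{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{property}{Property}
\newtheorem{example}{Example}

\newcommand{\negl}{\mathrm{negl}}
\newcommand{\kl}{\mathrm{kl}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ket}[1]{|#1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Tight parallel repetition for post-quantum public-coin arguments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Parallel repetition is the standard way to lower the soundness error of an interactive argument without adding rounds. For public-coin arguments and classical provers, $k$ repetitions turn error $\delta$ into $\delta^k$, up to a negligible term. Against quantum provers, however, the best known bound for $m$ rounds is $\exp(-\Omega((1-\delta)^2k/m^2))$, and Huang and Kalai asked whether the dependence on $m$ can be removed.
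In this paper, we prove that the optimal bound $\delta^k+\negl$ holds against quantum provers for any polynomial number of rounds. Our reduction is uniform and black-box, needs no cryptographic assumption, and allows the prover to interleave the sessions. It steers the prover towards success using complex powers of its value operators, whose imaginary exponents are determined by a single random angle. Furthermore, we obtain a Chernoff bound with the optimal exponent for threshold verifiers, and the bound $\exp(-(1-\delta)k/8)+\negl$ for simulatable verifiers with a private verdict. The latter covers all protocols that are public-coin except for the verifier's first message.
\end{abstract}

\tableofcontents

\section{Introduction}

In an interactive argument with soundness error $\delta$, no efficient prover convinces the verifier of a false statement with probability noticeably above $\delta$. To lower this error while keeping the number of rounds, we run $k$ sessions in parallel and accept if all of them accept. A prover can always attack the sessions independently, so the best soundness error we can hope for is
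\begin{align}
\delta^k+\negl. \label{eq:goal}
\end{align}
Proving \eqref{eq:goal} requires an efficient reduction that turns a prover who wins all $k$ sessions with probability $\eps$ into one who wins a single session with probability about $\eps^{1/k}$. For private-coin arguments this is impossible in general, under cryptographic assumptions \cite{BIN}. For \emph{public-coin} arguments and classical provers, \eqref{eq:goal} was proved for a constant number of rounds by Pass and Venkitasubramaniam \cite{PV}, and for a polynomial number by Chung and Liu \cite{CL}, building on \cite{HPWP,Wik}. Chung and Pass \cite{CP} gave a proof by relative entropy that also covers threshold verifiers. These reductions try many continuations from the same state of the prover. The problem is that the state of a quantum prover cannot be copied, and every trial disturbs it.

In this paper, we consider the post-quantum setting, in which the verifier and the messages are classical and the cheating prover is quantum. We prove \eqref{eq:goal} for every public-coin argument.

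The existing work on this setting follows three approaches.
\begin{enumerate}
\item The first restricts the number of messages. Bostanci, Qian, Spooner and Yuen \cite{BQSY} proved \eqref{eq:goal} for three-message protocols, even with quantum communication, extending the classical result of \cite{CHS}.
\item The second repairs the prover's state after every trial, using the rewinding technique of \cite{CMSZ}. In this way, Huang and Kalai \cite{HK} bounded the error of repeated $m$-round public-coin arguments by $\exp(-\Omega((1-\delta)^2k/m^2))+\negl$.
\item The third changes the protocol. Brakerski, Huang, Kalai and Spooner \cite{BHKS} proved \eqref{eq:goal}, and the exact binomial bound for thresholds, for any argument that is first run under homomorphic encryption.
\end{enumerate}

None of these gives \eqref{eq:goal} for the repetition of a general public-coin argument. The first stops at three messages. The third needs an additional assumption and produces a private-coin protocol. With the second, reducing the error from $1-1/p$ to $e^{-n}+\negl$ takes order $m^2p^2n$ sessions, while $pn$ suffice under \eqref{eq:goal}. Its reduction also depends on the number of qubits of the prover. Huang and Kalai \cite{HK} asked whether the dependence on $m$ can be removed and the analysis of \cite{CP} extended to quantum provers, whether there is a fully black-box proof, and whether repetition works for protocols that are public-coin except for the first round.

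\paragraph{Our contributions.}
We answer these questions affirmatively. All results hold for any polynomial number of rounds, and also for \emph{concurrent} repetition, where the prover decides how to interleave the sessions.
\begin{enumerate}
\item The optimal bound \eqref{eq:goal} for public-coin arguments, by a uniform black-box reduction (Theorem~\ref{theo:product}).
\item The Chernoff bound $\exp(-k\,\kl(t/k\,\|\,\delta))+\negl$ for a verifier that requires $t\geq\delta k$ accepting sessions, where $\kl$ is the binary relative entropy (Theorem~\ref{theo:threshold}).
\item The bound $\exp(-(1-\delta)k/8)+\negl$ for verifiers whose messages can be simulated exactly but whose verdict is private (Theorem~\ref{theo:private}).
\end{enumerate}
They all follow from one inequality for the probability of an individual transcript (Theorem~\ref{theo:pointwise}). Its proof avoids the chain rule for quantum relative entropy, whose failure is the obstacle pointed out in \cite{HK}.

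Our reduction is a quantum version of the rejection sampling strategy of H{\aa}stad, Pass, Wikstr\"om and Pietrzak \cite{HPWP}. We analyze it by complex interpolation of operators \cite{Stein,CCRSW}. The use of random imaginary powers to handle noncommutativity is known from rotated Petz recovery maps and multivariate trace inequalities \cite{Wilde,JRSWW,SBT}. Our circuits are built like the algorithm for the Petz map in \cite{GLMQW}, from tools of \cite{CW,GSLW}. Singular value transformation was previously used for rewinding in \cite{LMS,BQSY,BHKS}. What is new is an analytic family of operators that agrees with $k$ legal single-session strategies on $k$ arcs of the unit circle, and with the repeated prover, up to normalization, at the center of the disc.

\paragraph{Paper outline.}
In Section~\ref{sec:model}, we describe quantum provers and recall the classical reduction. Section~\ref{sec:embedding} introduces our reduction and its main inequality. We derive the repetition theorems for public coins in Section~\ref{sec:public} and treat private verdicts in Section~\ref{sec:private}. The circuit is described in Appendix~\ref{app:circuit}, and the remaining proofs are in Appendix~\ref{app:proofs}.

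\section{Quantum provers and their value operators\label{sec:model}}

An $m$-round public-coin verifier $V$ sends a uniform challenge from $\{0,1\}^\ell$ in each round and receives a classical reply. Its verdict is an efficiently computable function of the transcript. If the prover speaks first, we prepend a dummy challenge. We suppress the statement and the security parameter, in which $k$, $m$ and all lengths are polynomially bounded. We say that $V$ has \emph{soundness error} $\delta$ if every polynomial-size quantum prover with quantum advice is accepted with probability at most $\delta+\negl$. Logarithms are natural.

Suppose a prover interacts concurrently with $k$ independent verifiers. We divide the interaction into $N=km$ steps. A \emph{history} is a sequence $h=(c_1,a_1,\ldots,c_n,a_n)$ with $0\leq n\leq N$. For $n<N$, it determines the session $o(h)\in\{1,\ldots,k\}$ that issues the next challenge. In step $n$, the prover receives a challenge $c$, applies a unitary $U_n(c)$ on its finite-dimensional space $\mathcal H$, and measures an output register. The outcome $a$ lists the replies that it sends now and names the next session.

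Malformed or missing outputs are replaced by defaults, so every history $y$ of length $N$ contains $k$ complete transcripts. We write $x_j\in\{0,1\}$ for the verdict of session $j$. We may assume $o(\emptyset)=1$, since receiving a first challenge early cannot hurt the prover. A parallel prover is the special case that collects all $k$ challenges of a round before replying.

For a child $h'=(h,c,a)$ of a history $h$ of length $n-1$, let $K_{h'}=2^{-\ell/2}P_aU_n(c)$, where $P_a$ projects the output register onto $a$. Then
\begin{align}
\sum_a K_{(h,c,a)}^\dagger K_{(h,c,a)}=2^{-\ell}I\quad\text{for all }h\text{ and }c. \label{eq:kraus}
\end{align}
Let $\psi\in\mathcal H$ be the initial state. If the advice is mixed, $\mathcal H$ includes a purifying system that is never touched. A complete history $y$ with prefixes $h_0=\emptyset,h_1,\ldots,h_N=y$ occurs with probability
\[
\mu(y)=\|K_{h_N}\cdots K_{h_1}\psi\|^2 .
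\]
A \emph{black-box} reduction may use copies of the advice, access the output register, and call the unitaries $\sum_c|c\rangle\langle c|\otimes U_n(c)$, their inverses and their controlled versions. We count each call as one unit of time.

Now fix an efficiently decidable set $W$ of complete histories, such as those in which all sessions accept, and a parameter $\lambda\in(0,1)$. Define
\[
g(y)=\lambda+(1-\lambda)\mathbf 1\{y\in W\},\qquad Z=\sum_y\mu(y)g(y)\leq\mu(W)+\lambda .
\]
The \emph{value operators} are given by
\begin{align}
G_y=g(y)I\ \text{ for complete }y,\qquad G_h=\sum_{h'\text{ child of }h}K_{h'}^\dagger G_{h'}K_{h'}. \label{eq:value}
\end{align}
Two properties follow by induction from \eqref{eq:kraus} and \eqref{eq:value}.
\begin{enumerate}[label=(\Alph*)]
\item We have $\lambda I\preceq G_h\preceq I$. Hence $G_h^\alpha=\exp(\alpha\log G_h)$ is defined for every $\alpha\in\mathbb C$, and it is unitary if $\Re\alpha=0$.\label{prop:A}
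\item For a unit vector $u$, the number $\langle u,G_hu\rangle$ is the expectation of $g$ when the prover continues from history $h$ in state $u$. In particular, $\langle\psi,G_\emptyset\psi\rangle=Z$.\label{prop:B}
\end{enumerate}
The parameter $\lambda$ serves to exclude small eigenvalues. A regularization with this purpose also appears in the rewinding procedure of Chevalier, Holin and Vu \cite{CHV}.

\begin{example}\label{ex:classical}
Suppose the prover is classical and deterministic, so that $G_h$ can be replaced by the number $\gamma_h=\mathbb E[g\mid h]$. A step-by-step version of the reduction of \cite{HPWP} assigns session $j$ to the external verifier. In the steps of all other sessions, it uses rejection sampling to choose the child $h'$ with probability proportional to $\gamma_{h'}$. It produces $y$ with probability
\[
Q_j(y)=\mu(y)\prod_{n:\,o(h_{n-1})\neq j}\frac{\gamma_{h_n}}{\gamma_{h_{n-1}}}.
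\]
Each step is reweighted by exactly $k-1$ of these $k$ strategies. Therefore the product telescopes to $\prod_jQ_j(y)=\mu(y)^k(g(y)/Z)^{k-1}$.
\end{example}

\section{Embedding an external verifier with random phases\label{sec:embedding}}

The calculation in Example~\ref{ex:classical} reorders factors that do not commute in the quantum case. We will recover its conclusion as an inequality. For a child $h'$ of $h$ and $\alpha\in\mathbb C$, define
\begin{align}
T_{h'}(\alpha)=G_{h'}^{\alpha}\,K_{h'}\,G_h^{-\alpha}. \label{eq:tilt}
\end{align}

\begin{lemma}\label{lemma:instrument}
Let $h$ be an incomplete history. If $\Re\alpha=1/2$, then $\sum_{h'}T_{h'}(\alpha)^\dagger T_{h'}(\alpha)=I$, where the sum is over the children of $h$. If $\Re\alpha=0$, then $\sum_aT_{(h,c,a)}(\alpha)^\dagger T_{(h,c,a)}(\alpha)=2^{-\ell}I$ for every $c$.
\end{lemma}

Thus \eqref{eq:tilt} describes a measurement in both cases. For $\Re\alpha=1/2$, it chooses the challenge and the reply with a bias towards $W$, which is allowed in a session that the reduction runs itself. For $\Re\alpha=0$, the challenge is uniform and can come from an external verifier. In both cases we are free to choose the imaginary part of $\alpha$.

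\paragraph{Our general reduction.}
Let $\theta_l=2\pi l/k$ for $l=0,\ldots,k$. To embed the external verifier in session $j$, we draw one angle $\varphi$ uniformly from $(\theta_{j-1},\theta_j)$. In every step of session $l$, we then use the exponent
\begin{align}
\alpha_l(\varphi)=\frac12\,\mathbf 1\{l\neq j\}+\frac{\ii}{2\pi}\log\left|\frac{\sin((\varphi-\theta_l)/2)}{\sin((\varphi-\theta_{l-1})/2)}\right| . \label{eq:exponents}
\end{align}
We start the prover in the state
\begin{align}
\chi=\frac{G_\emptyset^{\beta}\psi}{\|G_\emptyset^{\beta}\psi\|},\qquad\text{where }\beta=\frac12\Big(1-\frac1k\Big). \label{eq:initial}
\end{align}
Algorithm~\ref{alg:embed} gives the resulting strategy. We denote the distribution of its output by $Q_j$.

\begin{algorithm}
\caption{Single-session prover with random phases}\label{alg:embed}
\textbf{Input:} Session index $j$, set $W$, parameter $\lambda$ and a $k$-session prover.\\
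\textbf{Output:} A complete history $y$ whose $j$-th transcript is that of the external verifier.
\begin{algorithmic}[1]
\State Draw $\varphi$ uniformly from $(\theta_{j-1},\theta_j)$, prepare $\chi$ and set $h=\emptyset$.
\For{$n=1,\ldots,N$}
\State $\alpha=\alpha_{o(h)}(\varphi)$
\If{$o(h)=j$}
\State Apply the unitary $G_h^{-\alpha}$ and receive $c$ from the external verifier.
\State Apply $U_n(c)$, measure the output $a$ and set $h'=(h,c,a)$.
\State Apply the unitary $G_{h'}^{\alpha}$.
\Else
\State Perform the measurement $\{T_{h'}(\alpha)\}$ to obtain a child $h'=(h,c,a)$.
\EndIf
\State Forward any reply for session $j$ contained in $a$, and set $h=h'$.
\EndFor
\State \Return $y=h$
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{theo:pointwise}
For every family of operators satisfying \eqref{eq:kraus} and every complete history $y$,
\begin{align}
\prod_{j=1}^kQ_j(y)\geq\mu(y)^k\left(\frac{g(y)}{Z}\right)^{k-1}. \label{eq:pointwise}
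\end{align}
\end{theorem}

The reason is that the exponents \eqref{eq:exponents} are boundary values of $k$ holomorphic functions on the unit disc, all of which equal $\beta$ at the center. When all exponents agree, the product of the operators \eqref{eq:tilt} along a history telescopes without any reordering, and we recover the original prover. The mean value property compares this point with the $k$ arcs of the boundary. The following example shows that the imaginary parts are needed for \eqref{eq:pointwise}.

\begin{example}
Let $k=2$ and $m=\ell=1$. The prover holds a qubit and does nothing in session $1$. In session $2$, it measures the qubit in the basis $\{\ket0,\ket1\}$ or $\{\ket+,\ket-\}$, depending on the challenge. Let $W$ be the event that the outcome is not $1$. On the qubit, the value operator before the measurement is $G=\mathrm{diag}(1,(1+\lambda)/2)$. Take $\psi$ proportional to $G^{1/4}\ket+$, so that the outcome $-$ has positive probability under $\mu$. If we delete the imaginary parts in \eqref{eq:exponents}, the strategy for $j=1$ applies the projectors to a multiple of $G^{-1/2}G^{1/4}\psi$, which is a multiple of $\ket+$. It never obtains the outcome $-$, and \eqref{eq:pointwise} fails.
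\end{example}

Taking logarithms in \eqref{eq:pointwise} gives the quantum counterpart of the relative entropy bound of Chung and Pass \cite{CP}. We write $D$ for the relative entropy of classical distributions.

\begin{corollary}\label{cor:entropy}
If $\mu(W)>k\lambda$, then
\[
\sum_{j=1}^kD\big(\mu(\,\cdot\mid W)\,\big\|\,Q_j\big)\leq\log\frac1{\mu(W)-k\lambda}.
\]
\end{corollary}

Although the value operators involve exponentially many histories, the strategy can be implemented efficiently.

\begin{proposition}\label{prop:efficient}
For every $\eta\in(0,1)$, there is a uniform black-box implementation of Algorithm~\ref{alg:embed} whose output distribution is within total variation distance $\eta$ of $Q_j$. Its running time and the number of copies of the advice are polynomial in $N$, $1/\lambda$, $1/\eta$, the message lengths and the time needed to decide $W$.
\end{proposition}

\section{Parallel repetition of public-coin arguments\label{sec:public}}

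\subsection{The optimal direct product bound}

We first let $W$ be the event that all sessions accept.

\begin{theorem}\label{theo:product}
Suppose a concurrent quantum prover convinces all of the public-coin verifiers $V_1,\ldots,V_k$ with probability $\eps$. For every $\eta\in(0,1)$ and every $j$, there is a uniform black-box reduction that convinces $V_j$ with probability $\hat v_j$, where
\[
\prod_{j=1}^k\hat v_j\geq\eps-\eta .
\]
Its running time is polynomial in $k$, $1/\eta$ and the running times of the verifiers. In particular, if a public-coin verifier has soundness error $\delta$ against quantum provers, its $k$-fold parallel or concurrent repetition has soundness error $\delta^k+\negl$.
\end{theorem}

Three remarks help to interpret this result.

First, the number of rounds affects only the running time. The reduction does not need to know $\eps$ or the number of qubits of the prover.

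Second, several copies of the advice are used only to prepare \eqref{eq:initial}, before the interaction starts. Copies are unavoidable for reductions that increase the success probability, and they are also used in \cite{BQSY,HK,BHKS}.

Third, the negligible term has the same origin as in the classical theorems, namely that the running time grows with $1/\eta$. Since the reduction is explicit, soundness against larger circuits can be converted into a smaller additive term.

\subsection{The Chernoff bound for threshold verifiers}

If the honest prover fails with noticeable probability, the repeated verifier should accept when at least $t$ sessions accept, for some $1\leq t\leq k$. Let $\tau=t/k$ and $\kl(p\|v)=p\log\frac pv+(1-p)\log\frac{1-p}{1-v}$, and set
\[
\Ch(v)=\begin{cases}\exp(-k\,\kl(\tau\|v)),&v\leq\tau,\\ 1,&v>\tau.\end{cases}
\]

\begin{theorem}\label{theo:threshold}
Suppose a concurrent quantum prover convinces at least $t$ out of $k$ copies of a public-coin verifier $V$ with probability $\eps$. For every $\eta\in(0,1)$, there is a uniform black-box reduction, with running time as in Theorem~\ref{theo:product}, that convinces $V$ with a probability $\hat v$ satisfying $\Ch(\hat v)\geq\eps-\eta$. In particular, if $V$ has soundness error $\delta\leq t/k$ against quantum provers, the threshold verifier has soundness error
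\[
\exp\big(-k\,\kl(t/k\,\|\,\delta)\big)+\negl .
\]
\end{theorem}

By Pinsker's inequality, the first term is at most $\exp(-2k(t/k-\delta)^2)$. This removes the factor $m^2$ from the exponent in the threshold theorem of \cite{HK}. The exponent $\kl(t/k\,\|\,\delta)$ is optimal, because winning each session independently with probability $\delta$ reaches the threshold with probability at least $\Ch(\delta)/(k+1)$ (see \eqref{eq:binomial}).

\section{A general approach: Verifiers with a private verdict\label{sec:private}}

So far, the reduction could evaluate the verdict of the external verifier on any continuation. This is impossible if, for example, the verifier first sends a public key and uses the secret key to decide. Many protocols for the classical verification of quantum computation have this form, which is why Huang and Kalai \cite{HK} asked about them. We consider the following class.

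\begin{property}[Simulatable verifier, cf.\ \cite{HPWP}]\label{property:sim}
An efficient classical verifier with a private random tape is \emph{simulatable} if there is a polynomial-time algorithm $S$ that, given a partial transcript and uniform coins, samples the verifier's next message from its conditional distribution given that transcript. The verdict may depend on the private tape.
\end{property}

This includes every verifier whose first message is arbitrary and whose later messages are fresh public coins.

Theorem~\ref{theo:pointwise} holds for every set $W$. We therefore choose a subset $A$ of the sessions and let $W$ be the event that the sessions in $A$ accept. For $j\notin A$, Algorithm~\ref{alg:embed} can then be run without the tape of the external verifier. A greedy choice of $A$, of the kind used in \cite{Raz}, makes the remaining sessions likely to accept given $W$.

\begin{theorem}\label{theo:private}
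Suppose a concurrent quantum prover convinces all of $k$ copies of a simulatable verifier $V$ with probability $\eps$. For every $\eta\in(0,1)$, there is a black-box reduction that convinces $V$ with a probability $\hat v$ satisfying
\[
\exp\big(-(1-\hat v)k/8\big)\geq\eps-\eta .
\]
It takes a subset of the sessions and a session index as additional advice, and runs in time polynomial in $k$, $1/\eta$ and the running times of $V$ and $S$. In particular, if $V$ has soundness error $\delta$ against quantum provers, its $k$-fold parallel or concurrent repetition has soundness error $\exp(-(1-\delta)k/8)+\negl$.
\end{theorem}

For $\delta\geq1/2$, we have $\delta^k\geq\exp(-2(1-\delta)k)$, so the exponent is optimal up to a constant factor. For small $\delta$, our bound is weaker than the bound $\delta^{k/2}$ known for classical provers \cite{CL}.

\section{Conclusion}

Our results have the following consequences for post-quantum arguments.
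\begin{enumerate}
\item Parallel repetition amplifies the soundness of a public-coin argument at the same rate against quantum provers as against classical ones, without any change to the protocol (Theorem~\ref{theo:product}).
\item Completeness and soundness errors can be reduced together at the rate of the Chernoff bound (Theorem~\ref{theo:threshold}).
\item If the verifier is simulatable, $O(pn)$ sessions reduce the error from $1-1/p$ to $e^{-n}+\negl$, whatever the number of rounds (Theorem~\ref{theo:private}).
\end{enumerate}
We do not know whether the Chernoff bound in Theorem~\ref{theo:threshold} can be replaced by the exact binomial tail. We also leave open whether the bound $\delta^{k/2}$ extends to quantum provers for simulatable verifiers, and whether exact simulation in Property~\ref{property:sim} can be relaxed to computational simulation.

\appendix

\section{Detailed description of the quantum circuit\label{app:circuit}}

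A unitary circuit \emph{block-encodes} an operator $M$ if it acts as $M$ when its input ancillas are set to zero and its output ancillas are projected onto zero. Running two such circuits with separate ancillas block-encodes the product.

If a circuit block-encodes $L$ and $\sum_{r<R}|b_r|\leq B$, then $B^{-1}\sum_{r<R}b_rL^r$ can be block-encoded with at most $R$ controlled uses of that circuit \cite{CW,GSLW}. To do so, prepare a register with amplitude $\sqrt{|b_r|/B}$ on each $r$ and the remaining amplitude on an extra symbol. Conditional on $r$, apply the phase of $b_r$ and $r$ copies of the circuit. Conditional on the extra symbol, flip a further ancilla. Finally, undo the preparation.

We also use the following result.

\begin{lemma}[Robust oblivious amplitude amplification {\cite[Theorem 28 of the full version]{GSLW}}]\label{lemma:oaa}
Let $d$ be an odd positive integer, $U$ a unitary, $\Pi$ and $\tilde\Pi$ projectors, and $J$ an isometry from the image of $\Pi$ to the image of $\tilde\Pi$. Suppose that $\|\sin(\frac{\pi}{2d})Ju-\tilde\Pi Uu\|\leq\sigma$ for all unit vectors $u$ in the image of $\Pi$. Then one can construct a unitary $\tilde U$ with $\|Ju-\tilde\Pi\tilde Uu\|\leq2d\sigma$ for all such $u$. It uses one ancilla and $O(d)$ applications of $U$, $U^\dagger$, NOT gates controlled on $\Pi$ or $\tilde\Pi$, and single-qubit gates.
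\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:efficient}]
Let $\xi=c_0\sqrt\lambda\,(\eta/N)^2$ for a sufficiently small absolute constant $c_0>0$.

\emph{The angle.} We abort if $\varphi$ is within $\pi\eta/(4k)$ of an endpoint of its interval, which happens with probability $\eta/4$. Otherwise, every sine in \eqref{eq:exponents} has absolute value at least $\eta/(4k)$. Hence all exponents $\alpha\in\{\beta,\pm\alpha_1(\varphi),\ldots,\pm\alpha_k(\varphi)\}$ satisfy
\[
|\Re\alpha|\leq\frac12,\qquad|\Im\alpha|\leq Y:=\frac1{2\pi}\log\frac{4k}{\eta}.
\]

\emph{The value operators.} The isometry $E_h=\sum_{c,a}\ket{c,a}\otimes K_{(h,c,a)}$ is implemented by preparing a uniform superposition of challenges, calling the prover once and copying its output register with CNOT gates. Let $K_{h\to y}$ be the product of the operators $K$ along the path from $h$ to a complete history $y$. By \eqref{eq:kraus} and \eqref{eq:value},
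\[
L_h:=\frac{I-G_h}{1-\lambda}=\sum_{y\notin W\text{ extending }h}K_{h\to y}^\dagger K_{h\to y}.
\]
Therefore $L_h$ is block-encoded by the circuit that runs all remaining steps coherently, flips an ancilla if the resulting history lies in $W$, and undoes the steps. This circuit uses $h$ only as a control, so it can also be applied to a superposition of histories of equal length.

\emph{Complex powers.} Since $0\preceq L_h\preceq I$, the binomial series gives
\[
G_h^\alpha=\sum_{r\geq0}b_rL_h^r,\qquad b_r=\binom{\alpha}{r}(\lambda-1)^r .
\]
For our exponents, $|\alpha-s+1|^2\leq s^2+Y^2$ for all integers $s\geq1$. Thus,
\[
\left|\binom{\alpha}{r}\right|^2\leq\prod_{s\geq1}\Big(1+\frac{Y^2}{s^2}\Big)=\frac{\sinh(\pi Y)}{\pi Y}\leq e^{\pi Y}=\Big(\frac{4k}\eta\Big)^{1/2}.
\]
With $B=2(4k/\eta)^{1/4}/\lambda$, it follows that $\sum_{r\geq R}|b_r|\leq\frac B2e^{-\lambda R}$ for every integer $R\geq0$. We keep the first $R=\lceil\lambda^{-1}\log(B/\xi)\rceil$ coefficients and round them with total error at most $\xi/2$. This requires only polynomially many binary digits of $\varphi$. We obtain an efficient block-encoding of $M_{h,\alpha}/B$, where
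\begin{align}
\|M_{h,\alpha}-G_h^\alpha\|\leq\xi\quad\text{for all }h. \label{eq:approx}
\end{align}

\emph{The steps.} For $\Re\alpha=1/2$, the required measurement consists of applying
\[
J=\sum_{c,a}\ket{c,a}\otimes T_{(h,c,a)}(\alpha)=\Big(\sum_{c,a}|c,a\rangle\langle c,a|\otimes G_{(h,c,a)}^\alpha\Big)E_h\,G_h^{-\alpha}
\]
and measuring the first register. By Lemma~\ref{lemma:instrument}, $J$ is an isometry. Replacing both powers by their approximations gives a block-encoding of $\tilde J/B^2$. By \ref{prop:A} and \eqref{eq:approx},
\[
\|\tilde J-J\|\leq\xi(\lambda^{-1/2}+\xi)+\xi\leq3\xi/\sqrt\lambda .
\]
Let $d=O(B^2)$ be the smallest odd positive integer with $\sin(\frac\pi{2d})\leq B^{-2}$. Rotating one more ancilla gives a block-encoding of $\sin(\frac\pi{2d})\tilde J$. We apply Lemma~\ref{lemma:oaa}, where both projectors only test whether registers of the reduction are zero. It yields a circuit $\tilde U$ with
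\[
\|Ju-\tilde\Pi\tilde Uu\|\leq e_0:=3\pi\xi/\sqrt\lambda
\]
for all unit inputs $u$. The part of $\tilde Uu$ outside the image of $\tilde\Pi$ has squared norm at most $1-(1-e_0)^2\leq2e_0$. Hence $\|Ju-\tilde Uu\|\leq e_0+\sqrt{2e_0}\leq\eta/(16N)$. For $\Re\alpha=0$, the unitaries $G_h^{-\alpha}$ and $G_{h'}^\alpha$ are implemented in the same way, with a single factor each. In total, we approximate at most $2N$ isometries.

\emph{The initial state.} We apply the block-encoding of $M_{\emptyset,\beta}/B$ to a fresh copy of $\psi$ and test whether the ancillas are zero. Since $\|G_\emptyset^\beta\psi\|\geq\sqrt\lambda\geq2\xi$, the test succeeds with probability at least $\lambda/(4B^2)$. The resulting state is then within distance $2\xi/\sqrt\lambda\leq\eta/8$ of $\chi$. We try $\lceil4B^2\lambda^{-1}\log(4/\eta)\rceil$ copies and abort if all fail, which happens with probability at most $\eta/4$.

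\emph{The total error.} The bounds for the isometries hold for all histories and all input states, including states entangled with a reference system. Therefore the errors in trace distance add up along the interaction. The two aborts contribute at most $\eta/2$, and the initial state and the isometries at most $\eta/4$ together. Compiling the reduction's own gates into a fixed universal gate set with total error $\eta/4$ completes the proof.
\end{proof}

\section{Omitted proofs\label{app:proofs}}

\begin{proof}[Proof of Lemma~\ref{lemma:instrument}]
We have
\[
T_{h'}(\alpha)^\dagger T_{h'}(\alpha)=G_h^{-\bar\alpha}K_{h'}^\dagger G_{h'}^{2\Re\alpha}K_{h'}G_h^{-\alpha}.
\]
If $\Re\alpha=1/2$, summing over the children and using \eqref{eq:value} gives $G_h^{-\bar\alpha+1-\alpha}=I$. If $\Re\alpha=0$, summing over $a$ and using \eqref{eq:kraus} gives $2^{-\ell}G_h^{-\bar\alpha-\alpha}=2^{-\ell}I$.
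\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:pointwise}]
For $|\zeta|<1$ and $l=1,\ldots,k$, define
\[
w_l(\zeta)=\frac1k+\frac1{\pi\ii}\Big(\log(1-\zeta e^{-\ii\theta_l})-\log(1-\zeta e^{-\ii\theta_{l-1}})\Big),
\]
with the principal branch of the logarithm. These functions are holomorphic, satisfy $w_l(0)=1/k$, and extend continuously to the unit circle outside the points $e^{\ii\theta_1},\ldots,e^{\ii\theta_k}$. Both logarithms have imaginary part in $[-\pi/2,\pi/2]$, so $|\Re w_l|\leq2$.

For $x\in(0,2\pi)$, we have $\log(1-e^{\ii x})=\log(2\sin(x/2))+\ii(x-\pi)/2$. We apply this to the representatives in $(0,2\pi)$ of $\varphi-\theta_l$ and $\varphi-\theta_{l-1}$, where $\varphi\in(\theta_{j-1},\theta_j)$. The first minus the second equals $2\pi-2\pi/k$ if $l=j$ and $-2\pi/k$ otherwise. Consequently,
\begin{align}
\Re w_l(e^{\ii\varphi})=\mathbf 1\{l=j\}\qquad\text{and}\qquad\frac{1-w_l(e^{\ii\varphi})}2=\alpha_l(\varphi). \label{eq:boundary}
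\end{align}

Fix a complete history $y$ with prefixes $h_0,\ldots,h_N$. Let $z_n(\zeta)=(1-w_{o(h_{n-1})}(\zeta))/2$ and
\[
\Phi(\zeta)=T_{h_N}(z_N(\zeta))\cdots T_{h_1}(z_1(\zeta))\,\chi .
\]
The function $\Phi$ is holomorphic with values in $\mathcal H$. It is bounded, because $\|G_h^\alpha\|\leq\lambda^{-|\Re\alpha|}$ by \ref{prop:A}. We evaluate it on the boundary and at the center.
\begin{enumerate}
\item By \eqref{eq:boundary} and Lemma~\ref{lemma:instrument}, $\|\Phi(e^{\ii\varphi})\|^2$ is the probability that Algorithm~\ref{alg:embed} outputs $y$, given the angle $\varphi\in(\theta_{j-1},\theta_j)$. In the steps of session $j$, the factor $2^{-\ell/2}$ in $K_{h'}$ accounts for the probability of the external challenge. Hence,
\begin{align}
Q_j(y)=\frac k{2\pi}\int_{\theta_{j-1}}^{\theta_j}\|\Phi(e^{\ii\varphi})\|^2\,d\varphi . \label{eq:arc}
\end{align}
\item At $\zeta=0$, every exponent equals $\beta$, so adjacent powers cancel and
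\[
\Phi(0)=G_y^\beta K_{h_N}\cdots K_{h_1}G_\emptyset^{-\beta}\chi=\frac{g(y)^\beta K_{h_N}\cdots K_{h_1}\psi}{\|G_\emptyset^\beta\psi\|}.
\]
By Jensen's inequality and \ref{prop:B}, $\|G_\emptyset^\beta\psi\|^2=\langle\psi,G_\emptyset^{1-1/k}\psi\rangle\leq Z^{1-1/k}$. Hence,
\begin{align}
\|\Phi(0)\|^2\geq\mu(y)\,(g(y)/Z)^{1-1/k}. \label{eq:center}
\end{align}
\end{enumerate}

Now let $s_1,\ldots,s_k>0$ and $\Psi(\zeta)=\Phi(\zeta)\prod_ls_l^{w_l(\zeta)/2}$, which is again bounded and holomorphic. The mean value property on circles of radius less than one and dominated convergence give $\Psi(0)=\frac1{2\pi}\int_0^{2\pi}\Psi(e^{\ii\varphi})\,d\varphi$. On the $j$-th arc, $\|\Psi\|^2=s_j\|\Phi\|^2$ by \eqref{eq:boundary}. The Cauchy--Schwarz inequality and \eqref{eq:arc} therefore imply
\[
\|\Phi(0)\|^2\prod_{l=1}^ks_l^{1/k}=\|\Psi(0)\|^2\leq\frac1{2\pi}\int_0^{2\pi}\|\Psi(e^{\ii\varphi})\|^2\,d\varphi=\frac1k\sum_{j=1}^ks_jQ_j(y).
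\]
For $s_j=1/(Q_j(y)+\sigma)$ with $\sigma>0$, the right side is at most one. Letting $\sigma\to0$ gives $\|\Phi(0)\|^{2k}\leq\prod_jQ_j(y)$. Together with \eqref{eq:center}, this proves \eqref{eq:pointwise}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:entropy}]
Write $\eps=\mu(W)$ and $\mu_W=\mu(\,\cdot\mid W)$. For $y\in W$, we have $g(y)=1$ and $\mu(y)=\eps\mu_W(y)$. Theorem~\ref{theo:pointwise} gives
\[
\prod_{j=1}^kQ_j(y)\geq\mu_W(y)^k\frac{\eps^k}{(\eps+\lambda)^{k-1}}\geq\mu_W(y)^k(\eps-k\lambda),
\]
where we used $(1+x)^{-(k-1)}\geq1-kx$ for $x=\lambda/\eps$. The claim follows by taking logarithms and averaging over $y\sim\mu_W$.
\end{proof}

In the remaining proofs we set $\lambda=\eta/(2k)$. We may assume $\eps>k\lambda$, since the claimed inequalities are trivial otherwise.

\begin{proof}[Proof of Theorem~\ref{theo:product}]
Pad the protocols to the same number of rounds and the same challenge length. Let $W$ be the event that all sessions accept, and let $v_j=Q_j(x_j=1)$. The data processing inequality gives
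\[
D\big(\mu(\,\cdot\mid W)\,\big\|\,Q_j\big)\geq\log\frac1{Q_j(W)}\geq\log\frac1{v_j}.
\]
By Corollary~\ref{cor:entropy}, $\prod_jv_j\geq\eps-\eta/2$. We apply Proposition~\ref{prop:efficient} with error $\eta/(2k)$. As all factors lie in $[0,1]$, the product changes by at most $\eta/2$, which proves the first claim.

For the second claim, suppose that $\eps\geq\delta^k+1/p$ for a polynomial $p$ and infinitely many security parameters. Take $\eta=1/(2p)$ and choose $j$ uniformly at random. The resulting prover is efficient, and its success probability $\hat v=\frac1k\sum_j\hat v_j$ satisfies $\hat v^k\geq\prod_j\hat v_j\geq\delta^k+1/(2p)$. Since $v\mapsto v^k$ is increasing and $k$-Lipschitz on $[0,1]$, we get $\hat v\geq\delta+1/(2kp)$ infinitely often. This contradicts soundness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:threshold}]
Let $W=\{\sum_jx_j\geq t\}$, $p_j=\mu(x_j=1\mid W)$ and $v_j=Q_j(x_j=1)$. Denote their averages by $\bar p$ and $\bar v$, and note that $\bar p\geq\tau$. Joint convexity, data processing and Corollary~\ref{cor:entropy} give
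\[
k\,\kl(\bar p\|\bar v)\leq\sum_{j=1}^k\kl(p_j\|v_j)\leq\log\frac1{\eps-\eta/2}.
\]
If $\bar v\leq\tau$, then $\kl(\tau\|\bar v)\leq\kl(\bar p\|\bar v)$, so $\Ch(\bar v)\geq\eps-\eta/2$. If $\bar v>\tau$, this holds trivially.

To handle the implementation error, let $f(v)=\binom ktv^t(1-v)^{k-t}$. Since $t$ is a mode of the binomial distribution with parameters $k$ and $\tau$, we have $f(\tau)\geq1/(k+1)$. For $v\leq\tau$,
\begin{align}
\Ch(v)=f(v)/f(\tau)\leq(k+1)f(v). \label{eq:binomial}
\end{align}
Coupling the $k$ Bernoulli variables shows that $f$ is $k$-Lipschitz. Hence the nondecreasing function $\Ch$ is $k(k+1)$-Lipschitz on $[0,1]$. Choosing $j$ uniformly and applying Proposition~\ref{prop:efficient} with error $\eta/(2k(k+1))$ gives $\Ch(\hat v)\geq\eps-\eta$.

For every inverse polynomial $\eta$, soundness gives $\hat v\leq\delta+\negl$, and therefore $\eps\leq\Ch(\delta)+\eta+\negl$. This proves the second claim.
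\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:private}]
We first adapt the model of Section~\ref{sec:model}. Any prover learns about the tape of $V$ only through the messages of $V$. Conditional on the transcript and on everything outside this session, the tape is therefore uniform among those consistent with the transcript. Hence the joint distribution of transcripts and verdicts is unchanged if we generate the messages with $S$ and draw the verdict at the end, from its conditional distribution given the transcript. This last step need not be efficient.

Fix $A\subseteq\{1,\ldots,k\}$. The uniform string $c$ of a step now denotes coins, padded to a common length. For a session in $A$, the coins of its first step are its private tape, its later coins are ignored, and its messages are computed by $V$. For a session outside $A$, the coins of each step are those of $S$. The prover receives the resulting message in place of $c$. Equation~\eqref{eq:kraus} still holds and the isometries $E_h$ remain efficient. Moreover, the event $W_A$ that all sessions in $A$ accept is efficiently decidable from the history. Thus Corollary~\ref{cor:entropy} and Proposition~\ref{prop:efficient} apply with $W=W_A$.

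Let $j\notin A$. The prover's unitaries, the messages of later steps and the event $W_A$ depend on past coins of session $j$ only through its messages. The same is then true for the value operators and for the circuits of Appendix~\ref{app:circuit}. Consequently, Algorithm~\ref{alg:embed} can be run against the real verifier in session $j$, recording its messages in place of the coins. Let $v_j^A$ be the resulting acceptance probability, and let $p_j^A=\mathbb P(x_j=1\mid W_A)$ in the original interaction. In both experiments, the verdict $x_j$ has the same conditional distribution given the history.

Define $\Lambda>0$ by $e^{-k\Lambda}=\eps-\eta/2$. We apply data processing to Corollary~\ref{cor:entropy}, drop the nonnegative terms with $j\in A$, and use $\mathbb P(W_A)\geq\eps$. This gives
\begin{align}
\sum_{j\notin A}\kl(p_j^A\|v_j^A)\leq k\Lambda\quad\text{for every }A. \label{eq:budget}
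\end{align}

Next we choose $A$. Start with $A_0=\emptyset$, and obtain $A_{s+1}$ from $A_s$ by adding an index $j\notin A_s$ that minimizes $p_j^{A_s}$. Call the minimum $\rho_s$. For $n=\lceil k/2\rceil$,
\[
\prod_{s=0}^{n-1}\rho_s=\mathbb P(W_{A_n})\geq\eps\geq e^{-k\Lambda}.
\]
So some $s<n$ has $\rho_s\geq e^{-2\Lambda}\geq1-2\Lambda$. Let $A=A_s$. More than $k/2$ indices lie outside $A$, and each of them satisfies $1-p_j^A\leq2\Lambda$. By \eqref{eq:budget}, one of them also satisfies $\kl(p_j^A\|v_j^A)\leq2\Lambda$. Fix this $j$, and write $p=p_j^A$ and $v=v_j^A$.

Jensen's inequality and $-\log x\geq1-x$ give
\[
\kl(p\|v)\geq2\Big(1-\sqrt{pv}-\sqrt{(1-p)(1-v)}\Big)\geq\big(\sqrt{1-p}-\sqrt{1-v}\big)^2 .
\]
Therefore $\sqrt{1-v}\leq\sqrt{1-p}+\sqrt{2\Lambda}\leq2\sqrt{2\Lambda}$, that is,
\[
\exp\big(-(1-v)k/8\big)\geq e^{-k\Lambda}=\eps-\eta/2 .
\]
The left side is $k/8$-Lipschitz in $v\in[0,1]$. Applying Proposition~\ref{prop:efficient} with error $\eta/k$ and advice $(A,j)$ proves the first claim. The second follows as in the proof of Theorem~\ref{theo:threshold}.
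\end{proof}

\end{document}
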